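\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tb}{t_{\mathbf b}}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\bO}{\overline{\Omega}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
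\title[Global dynamics past an obstacle]{Global dynamics of the Boltzmann equation past an obstacle of arbitrary shape at any Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hard sphere Boltzmann equation outside a body placed in a uniform stream. The classical global theory of Ukai and Asano requires a slow stream and a convex body. We treat every Mach number, provided that the Knudsen number is large. The body may be any $C^1$ obstacle with connected exterior if its wall is partly diffuse, and any convex $C^1$ obstacle if purely specular reflection is allowed. The wall temperature is arbitrary. We prove that localized initial data of arbitrarily large amplitude produce global solutions, and that all of them converge at an algebraic rate to one asymptotically stable steady flow. Near the body this flow is within $O(\mathrm{Kn}^{-1})$ of free molecular flow. Its far field changes character at Mach number one.
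\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A rarefied gas streaming past a solid body is described by the Boltzmann equation
\begin{equation}\label{boltz}
\p_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0,\qquad x\in\Omega,\ v\in\R^3,
\end{equation}
where $F\ge0$ approaches, far from the body, the Maxwellian
\[
\mu(v)=(2\pi)^{-3/2}e^{-|v-U|^2/2},\qquad U\in\R^3 .
\]
The speed of sound is $c_s=\sqrt{5/3}$ and the Mach number is $|U|/c_s$. For hard spheres $Q(g,h)=Q^+(g,h)-\nu[g]h$, where
\[
Q^+(g,h)=\int_{\R^3}\!\int_{\mathbb S^2}|(v-u)\cdot\omega|\,g(u')h(v')\,d\omega\,du,\qquad
\nu[g]=2\pi\int_{\R^3}|v-u|\,g(u)\,du,
\]
with $v'=v-((v-u)\cdot\omega)\omega$ and $u'=u+v-v'$. The unit of length is the mean free path, so the size of the body is the inverse Knudsen number $\e=\mathrm{Kn}^{-1}\le1$.

\begin{definition}[Obstacle and wall]\label{def:wall}
Let $\OO_1\subset B(0,1)$ be a nonempty open set with $C^1$ boundary such that $\R^3\setminus\overline{\OO_1}$ is connected. Put $\OO=\e\OO_1$ and $\Omega=\R^3\setminus\overline\OO$, and let $n$ be the unit normal pointing into $\Omega$. The accommodation coefficient $\alpha\in[0,1]$ and the wall temperature $T_w$ are Borel functions on $\p\OO_1$, carried to $\p\OO$ by scaling, with $0<\inf T_w\le\sup T_w<\infty$. We assume one of the following:
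\[
\text{(W1)}\quad \alpha_0:=\inf\alpha>0,\qquad\qquad\text{(W2)}\quad \OO_1\text{ is convex}.
\]
\end{definition}

On $\p\OO$ we impose Maxwell's condition $F=\RR F$ for $v\cdot n>0$, where
\begin{gather*}
\RR F(x,v)=(1-\alpha)F(x,v-2(v\cdot n)n)+\alpha\,\mu_x(v)\,\mathcal JF(x),\\
\mathcal JF(x)=\int_{u\cdot n<0}F(x,u)|u\cdot n|\,du,\qquad \mu_x(v)=\frac{e^{-|v|^2/(2T_w(x))}}{2\pi T_w(x)^2}.
\end{gather*}
Specular reflection is the case $\alpha=0$. We fix $0<a<\min\{\frac14,\frac1{2\sup T_w}\}$ and the weights
\[
w(v)=\jv^5e^{a|v|^2},\qquad w'(v)=\jv^4e^{a|v|^2},\qquad \jv=(1+|v|^2)^{1/2}.
\]
The backward hitting time and position are
\[
\tb(x,v)=\inf\{s\ge0:\ x-sv\in\OO\}\in[0,\infty],\qquad \xb(x,v)=x-\tb v .
\]

\begin{definition}[Solution]
A solution on $[0,T]$ is a nonnegative Borel function $F$ on $[0,T]\times\bO\times\R^3$, with $wF$ bounded, such that at every point
\begin{equation}\label{mild}
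\begin{split}
F(t,x,v)={}&\one_{t\le\tb}F_0(x-tv,v)+\one_{t>\tb}\RR F(t-\tb,\xb,v)\\
&+\int_0^{\min\{t,\tb\}}Q(F,F)(t-s,x-sv,v)\,ds .
\end{split}
\end{equation}
It is \emph{steady} if it does not depend on $t$.
\end{definition}

Solutions can be restarted and concatenated in time. No compatibility condition is placed on $F_0$. The following lemma is proved in Section \ref{sec:scat}.

\begin{lemma}[Local existence]\label{lem:loc}
If $0\le wF_0\le A$, there is a unique solution on $[0,c/(1+A)]$, and $wF\le CA$. The constants $c,C>0$ do not depend on $\e$.
\end{lemma}

\subsection{Historical background}
The mathematical theory of \eqref{boltz} in exterior domains begins with Ukai and Asano \cite{UA1,UA2}. They constructed steady flows past a convex body and proved their stability when $|U|$ is small. A small temperature difference was added in \cite{UYZ}. Esposito, Guo and Marra \cite{EGM} obtained steady flows at small Knudsen and Mach numbers, and Guo and Jung \cite{GJ} studied the unsteady problem in that regime. In all these works the solution is uniformly close to a global Maxwellian.

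A second line of work concerns regularity. Kim and Lee \cite{KL} proved $C^{\frac12-}$ regularity outside a uniformly convex obstacle with specular reflection, and An and Lee \cite{AL} reached the exponent $\frac12$. These theorems allow large data, but only for a short time.

This leaves open the question that motivates the exterior problem in the first place: what does the gas do for large times when the stream is fast? The molecules leaving the body then differ from $\mu$ by an amount of order one, and they do so forever. At large Knudsen number, which is the regime of high altitude flight, one expects convergence to a state close to free molecular flow, with a relative correction of order $\mathrm{Kn}^{-1}$ to the drag \cite{Sone,SLKD}. We know of no published proof of global existence or stability in this situation. Steady problems at large Knudsen number in bounded domains go back to Maslova \cite{Mas}. Near vacuum, Illner and Shinbrot \cite{IS} obtained global solutions from dispersion. That argument is not available here, because the gas fills space and every molecule eventually collides.

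\subsection{Main Theorem}
Let $D_0=\{|k|\ge1\}$, $r_j=2^{-j}$, and $D_j=\{r_j\le|k|<2r_j\}$ for $j\ge1$. Let $\Pi_j$ be the Fourier projection in $x$ onto $D_j$. For $0<\beta<\frac32$, let $B^\beta$ consist of the sums $f=\sum_{j\ge0}\Pi_jf$ with
\[
\|f\|_{B^\beta}=\sup_{j\ge0}r_j^\beta\|\Pi_jf\|_{L^2}<\infty .
\]
This is $L^2$ at high frequencies and $\dot B^\beta_{2,\infty}$ at low frequencies. For a space $E$ of functions of $x\in\R^3$ we put
\[
\nn g_E=\sup_vw(v)\|g(\cdot,v)\|_E,\qquad \nn g'_E=\sup_vw'(v)\|g(\cdot,v)\|_E .
\]
The subscript $\infty$ stands for the supremum over all $x$, and the subscript $q,\infty$ for the normed space weak $L^q$. Differences such as $h=F-\mu$ are always extended by zero inside $\OO$. We also write $[g]=\nn g_\infty+\nn g_{B^{1/2}}$.

\begin{theorem}\label{thm:main}
Let $U\in\R^3$ be arbitrary, let the obstacle and wall be as in Definition \ref{def:wall}, and let $0<\theta<\frac14$. There is $\e_0>0$ such that for $0<\e\le\e_0$ there is a steady solution $F_*=\mu+h_*$ with
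\begin{equation}\label{steadybd}
\nn{h_*}_\infty\le C,\qquad \nn{h_*}_{B^{1/2}}\le C\e,\qquad \nn{h_*}_{3,\infty}\le C\e^{2/3},
\end{equation}
and $\sup_vw|h_*|\to0$ as $|x|\to\infty$, which has the following properties.
\begin{enumerate}
\item \emph{(Large data.)} For every $A_*\ge1$ there is $\lambda_*>0$ such that, if $F_0\ge0$ and
\begin{equation}\label{data}
w|F_0-\mu|\le g_0(x),\qquad \sup g_0\le A_*,\qquad \lambda:=\e+\|g_0\|_{L^2}\le\lambda_*,
\end{equation}
then the solution with datum $F_0$ is global and
\begin{equation}\label{decay}
\nn{F(t)-F_*}_\infty\le C(1+t)^{-\theta}\,[F_0-F_*],\qquad t\ge0,
\end{equation}
with $C$ depending on $A_*$.
\item \emph{(Stability.)} There is $\delta_0>0$ such that every $F_0\ge0$ with $[F_0-F_*]\le\delta_0$ gives a global solution satisfying \eqref{decay}.
\item \emph{(Uniqueness.)} For every $A$ there is $\eta>0$ such that, if $\e\le\eta$, any steady solution $\mu+h$ with $\nn h_\infty\le A$ and $\nn h_{3,\infty}\le\eta$ equals $F_*$.
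\end{enumerate}
The constants $C,\lambda_*,\delta_0,\eta$ do not depend on $\e$.
\end{theorem}

For comparison, we recall the earlier result.

\smallskip
\noindent\textbf{Theorem of \cite{UA1,UA2}} (simplified version). If $\OO$ is convex and $|U|$ is small, then under suitable reflection laws there is a steady solution close to $\mu$, and it attracts nearby data.

\smallskip
The next two theorems describe $F_*$. The free molecular flow $F_{\rm fm}$ is the unique function with $wF_{\rm fm}$ bounded that equals $\mu(v)$ where $\tb=\infty$ and $\RR F_{\rm fm}(\xb,v)$ elsewhere (see Lemma \ref{lem:scat}). As a function of $x/\e$ it does not depend on $\e$. The force on the body and the energy it gives to the gas per unit time are
\[
\DD=-\int_{\p\OO}\int v\,(v\cdot n)F_*\,dv\,dS,\qquad \mathfrak q=\int_{\p\OO}\int\frac{|v|^2}2(v\cdot n)F_*\,dv\,dS .
\]

\begin{theorem}\label{thm:fm}
For $x\in\bO$ with $|x|\le\e$ we have $|F_*-F_{\rm fm}|\le C\e|v|^{-1}e^{-c|v|^2}$. In particular $\e^{-2}\DD$ and $\e^{-2}\mathfrak q$ differ from their free molecular values by $O(\e)$.
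\end{theorem}

\begin{theorem}\label{thm:far}
Let $U\ne0$, and let $\mathsf p=\frac13\int|v-U|^2h_*\,dv$ be the linearized pressure disturbance.
\begin{enumerate}
\item If $|U|<c_s$, then $\mathsf p\in L^2(\R^3)$.
\item If $|U|\ge c_s$ and $\frac23\mathfrak q+\big(\frac23+\frac{c_s^2}{|U|^2}\big)U\cdot\DD\ne0$, then $\mathsf p\notin L^2(\R^3)$. The second condition holds for a convex specular obstacle when $\e$ is small.
\item If $|U|>c_s$, then $\mathsf p\in L^2(\Gamma)$ for every closed cone $\Gamma$ with vertex $0$ that meets the Mach cone $\bigcup_{t\ge0}\{|x-tU|\le c_st\}$ only at $0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Take the size of the body as the unit of length, and fix any $F_0\ge0$ with $w|F_0-\mu|\le g\in L^2\cap L^\infty$. In our units $g_0=g(\cdot/\e)$ has $L^2$ norm $\e^{3/2}\|g\|_{L^2}$. So \emph{every} such datum, however large, gives a global solution converging to $F_*$ once $\mathrm{Kn}$ is large enough. The datum may contain vacuum regions. The choice $F_0=\mu$ describes a body that is set in motion impulsively.
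\end{remark}

\begin{remark}
The threshold $\e_0$ depends on $U$ and on the body. We prove nothing for a fast stream at moderate or small Knudsen number, nor for a non-convex body whose wall is purely specular. We do not claim that the rate in \eqref{decay} is optimal.
\end{remark}

\subsection{Proof sketch of Theorem \ref{thm:main}}\

\textbf{(Step 1: Scattering)} Without collisions, a molecule escapes from the cavities of the body after a bounded expected number of reflections. This gives a comparison principle that is uniform in $\e$. The visibility argument is in the spirit of the theory of stochastic billiards \cite{CPSV}.

\textbf{(Step 2: The body as a source)} We split the disturbance into a beam, carried by the rays that have met the body, and a remainder that solves an equation in the whole space. The beam has amplitude of order one but mass $O(\e^2)$. Translation invariant norms of the remainder are insensitive to $U$, so nothing special happens at Mach number one. Viewing the obstacle as a perturbation of the whole space goes back to \cite{UA1}. The critical estimate follows the weak $L^3$ theory of the Navier--Stokes equations \cite{Yam}, and $\dot B^{1/2}_{2,\infty}$ was used for the forced Boltzmann equation in \cite{DN}. To allow hot walls we enlarge the weight, following \cite{Caf,GMM}.

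\textbf{(Step 3: Large amplitude)} Velocity averages of the disturbance are small except near the body. A molecule of speed $|v|\gg\e$ crosses that region too quickly to be affected. Slow molecules are affected at order one, but they contribute little to velocity averages, and they are controlled by a lower bound on the collision frequency. This step uses the $L^2$--$L^\infty$ method of \cite{Guo} and ideas from its large amplitude form \cite{DHWY}.

\textbf{(Step 4: Conclusion)} The difference of two solutions decays as soon as both are bounded, both are small in weak $L^3$, and \emph{one} of them has a collision frequency bounded below. Comparing a solution with its time translates produces $F_*$. The same estimate gives stability and uniqueness.

\section{Preliminaries}

Constants $c,C$ depend only on $U,\OO_1,\alpha,T_w,a,\theta$, and $C_A$ depends also on $A$. We write $\nu=\nu[\mu]$. Throughout, $\nu_*\in(0,1]$ is a constant with $\nu\ge\nu_*\jv$. It will be fixed in the proof of Lemma \ref{lem:boot}, in terms of $U$ and the wall alone. For a function of $v$ and $W\in\{w,w'\}$ put
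\[
|g|_W=\sup W|g|,\qquad m(g)=\int e^{a|v|^2}|g|\,dv\le C|g|_{w'},\qquad \gamma=\tfrac19 .
\]

\begin{lemma}\label{lem:Q}
We have $Q^+(g,h)=Q^+(h,g)$ and $|\nu[g]|\le C\jv m(g)$. Moreover, for $0<a'\le a$,
\begin{gather}
W|Q^+(g,h)|\le C|h|_W\min\big\{\jv^{-1}|g|_W,\ |g|_W^{1-\gamma}m(g)^\gamma\big\},\label{Q1}\\
|Q^+(g,h)|\le C_{a'}\,e^{-a'|v|^2}\sup\big(e^{a'|\cdot|^2}|h|\big)\int\frac{e^{a'|v'|^2}|g(v')|}{|v-v'|}\,dv' .\label{Q2}
\end{gather}
\end{lemma}
\begin{proof}
The bound on $\nu[g]$ is clear. For fixed $u,v$, the measure $|(v-u)\cdot\omega|\,d\omega$ makes $v'$ uniformly distributed on the sphere with diameter $[u,v]$, and $u'$ is the antipodal point. So $u'$ and $v'$ may be exchanged. Write $u=v+s\omega+y$ with $y\perp\omega$, so that $v'=v+s\omega$. Integrating first in $y$ gives, for $\phi\ge0$,
\begin{equation}\label{carl}
\iint|(v-u)\cdot\omega|\,e^{-a'|u|^2}\phi(v')\,d\omega\,du\le\frac{2\pi}{a'}\int\frac{\phi(v')}{|v-v'|}\,dv' .
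\end{equation}
Together with $|u'|^2+|v'|^2=|u|^2+|v|^2$ this proves \eqref{Q2}. Conservation of energy also gives
\[
\frac{W(v)}{W(u')W(v')}\le Ce^{-a|u|^2}\big(\langle u'\rangle^{-4}+\langle v'\rangle^{-4}\big),
\]
and \eqref{carl} yields the first bound in \eqref{Q1}. Since $\int\phi(v')|v-v'|^{-1}dv'\le C\|\phi\|_{L^\infty}^{1/3}\|\phi\|_{L^1}^{2/3}$, \eqref{Q2} gives
\[
W|Q^+(g,h)|\le C\jv^5|h|_W|g|_W^{1/3}m(g)^{2/3}.
\]
The geometric mean of the two bounds, with exponents $\frac56$ and $\frac16$, is the second bound in \eqref{Q1}.
\end{proof}

The linearized operator is $\LL=\nu-K$, where $Kg=2Q^+(\mu,g)-\mu\nu[g]$. Let $P$ be the orthogonal projection of $\mathfrak H=L^2(\mu^{-1}dv)$ onto the span of $\mu,v\mu,|v|^2\mu$. It is defined whenever $m(g)<\infty$, and $P\LL g=PQ(g,g)=0$. Put
\[
S_0(t)g=e^{-\nu t}g(x-tv,v),\qquad \TT g(t)=\int_0^tS_0(t-s)g(s)\,ds .
\]
Let $E,E_1,E_2$ be Lebesgue, weak Lebesgue or supremum norms, with multiplication bounded from $E_1\times E_2$ to $E$. Minkowski's inequality and Lemma \ref{lem:Q} give, for every $\delta>0$,
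\begin{gather}
\nn{Kg}_E\le C\nn g'_E,\qquad \nn{Kg}'_E\le\delta\nn g'_E+C_\delta\int e^{a|v|^2}\|g(\cdot,v)\|_E\,dv,\label{K}\\
\nn{Q(g,h)}'_E\le C\nn g_{E_1}\nn h_{E_2}.\label{Qprod}
\end{gather}

We treat two time weights together. For $\vartheta\in\{0,\theta\}$ set
\begin{equation}\label{expo}
\varrho(t)=(1+\nu_*t)^\vartheta,\qquad \beta=\tfrac12+2\vartheta,\qquad q=\frac3{1-2\vartheta},\qquad \frac1p=\frac13+\frac1q .
\end{equation}
Thus $3\le q<6$ and $\frac3p-\frac32=1-\beta$. With $\kappa=\frac12\nu_*\jv$ we have
\begin{equation}\label{weight}
\varrho(t)e^{-\nu_*\jv s}\le\varrho(t-s)e^{-\kappa s},\qquad 0\le s\le t .
\end{equation}
Since $\int_0^\infty\jv e^{-\kappa s}ds\le C$, the operator $\TT$ gains one power of $\jv$:
\begin{equation}\label{gain}
\varrho(t)\nn{\TT g(t)}_E\le C\sup_{s\le t}\varrho(s)\nn{g(s)}'_E .
\end{equation}

\begin{lemma}\label{lem:besov}
\emph{(1)} Let $0<\beta<\frac32$, $q=6/(3-2\beta)$ and $f^\flat=f-\Pi_0f$. Then
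\[
\|f^\flat\|_{L^\infty}\le C_\beta\|f\|_{B^\beta},\qquad \|f\|_{L^{q,\infty}}\le C_\beta\big(\|f\|_{B^\beta}+\|f\|_{B^\beta}^{2/q}\|f\|_{L^\infty}^{1-2/q}\big).
\]
\emph{(2)} For $j\ge1$ and $1<p<2$,
\[
\|\Pi_jf\|_{L^2}\le Cr_j^{3/2}\|f\|_{L^1},\qquad \|\Pi_jf\|_{L^2}\le C_p\,r_j^{3/p-3/2}\|f\|_{L^{p,\infty}} .
\]
\end{lemma}
\begin{proof}
(1) Let $\|f\|_{B^\beta}=1$. For $i\ge1$, the part of $f^\flat$ with $j\ge i$ is bounded by $Cr_i^{3/q}$, and the part with $j<i$ has $L^2$ norm at most $Cr_i^{-\beta}$. Hence $|\{|f^\flat|>Cr_i^{3/q}\}|\le Cr_i^{-3}$, so $f^\flat\in L^\infty\cap L^{q,\infty}$. For $\Pi_0f$, interpolate between $L^2$ and $L^\infty$.

(2) The first bound follows from Plancherel's theorem. For the second, normalize $f$ and split it at height $r_j^{3/p}$ into an $L^1$ part and an $L^2$ part.
\end{proof}

The only result that we quote about the linearized equation is the spectral theorem of Ellis and Pinsky \cite{EP}; see also \cite{UY,Ger}. It is stated there for $U=0$. A Galilean transformation multiplies the semigroup by $e^{-itU\cdot k}$. We write $\hat k=k/|k|$.

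\begin{proposition}[\cite{EP,UY}]\label{prop:EP}
The operator $K$ is bounded on $\mathfrak H$. There is $k_0\in(0,1]$ such that, in operator norm on $\mathfrak H$ and uniformly in $k\ne0$,
\[
e^{-t(iv\cdot k+\LL)}=\one_{|k|\le k_0}\sum_le^{-t\lambda_l(k)}P_l(k)+O(e^{-ct}).
\]
The sum is finite, $\operatorname{Re}\lambda_l\ge c|k|^2$, and
\[
\lambda_l=\lambda_l^0+O(|k|^3),\qquad \lambda^0_l=i(U\cdot k+c_l|k|)+a_l|k|^2,\qquad P_l(k)=P^0_l(\hat k)+O(|k|).
\]
Here $a_l>0$, and the $P_l^0$ are mutually orthogonal projections with sum $P$. Two indices $l=\pm$ have $c_\pm=\pm c_s$ and $a_+=a_-$, and $P^0_\pm$ projects onto the unit vector
\[
\phi_\pm=\frac\mu{\sqrt2}\Big(\frac{|v-U|^2}{3c_s}\pm(v-U)\cdot\hat k\Big).
\]
For the other indices $c_l=0$.
\end{proposition}

\section{Collisionless scattering}\label{sec:scat}

For $y\in\p\OO$ and a bounded Borel function $f$ on $\p\OO$, put
\begin{align*}
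\pi_0(y)&=\frac1\pi\int_{\omega\cdot n<0}\one_{\tb(y,\omega)=\infty}|\omega\cdot n|\,d\omega,\\
\VV_0f(y)&=\frac1\pi\int_{\omega\cdot n<0}\one_{\tb(y,\omega)<\infty}f(\xb(y,\omega))|\omega\cdot n|\,d\omega,
\end{align*}
where $\omega\in\mathbb S^2$. These objects are invariant under scaling, and $\pi_0+\VV_01=1$.

\begin{lemma}\label{lem:vis}
There are $i_0\in\mathbb N$ and $c>0$ such that $\max_{0\le i<i_0}\VV_0^i\pi_0\ge c$ on $\p\OO$.
\end{lemma}
\begin{proof}
Call $y\in\p\OO$ good if some $\VV_0^i\pi_0$ is bounded below by a positive constant near $y$, and bad otherwise. Good points form an open set. By compactness it suffices to show that no point is bad.

Write $y\sim y'$ if the open segment between the boundary points $y$ and $y'$ lies in $\Omega$ and is transversal to $\p\OO$ at both ends. This relation is symmetric and open. Consider the rays that leave $y$ transversally into $\Omega$. By Sard's theorem for the radial projection from $y$, almost every such ray either never meets $\overline\OO$ again, or first meets it at a point $y'\sim y$. Both alternatives persist under small changes of $y$ and of the direction. In the first case $y$ is good. In the second case $y$ is good if $y'$ is good, and conversely by symmetry.

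Thus a bad point $y$ is related to a bad point $y'$. All boundary points near $y$ are related to $y'$, so they are bad. The bad set is therefore a union of components of $\p\OO$. If it is nonempty, choose $y$ in it with $|y|$ maximal. The component of $\p\OO$ through $y$ separates $\R^3$. Since $\Omega$ is connected and unbounded, it lies on the unbounded side, so $n(y)=y/|y|$. Every ray leaving $y$ then stays outside $\overline{B(0,|y|)}$ and meets no bad point. Hence $y$ is good, a contradiction.
\end{proof}

Define $\BB g(x,v)=\one_{\tb<\infty}\RR g(\xb,v)$ for $x\in\bO$.

\begin{lemma}[Comparison principle]\label{lem:scat}
For every radial function $\phi\ge0$,
\begin{equation}\label{scat}
\sum_{i\ge0}\BB^i\phi\le\phi^\sharp:=C\Big(\phi+w^{-1}\int|v|\phi\,dv\Big).
\end{equation}
Consequently, if $f\ge0$, $w'f$ is bounded on $[0,T]\times\bO\times\R^3$, and
\[
f(t,x,v)\le\phi(v)+\one_{\tb<t}\RR f(t-\tb,\xb,v),
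\]
then $f\le\phi^\sharp$. The same holds for time independent $f$ with $f\le\phi+\BB f$.
\end{lemma}
\begin{proof}
Note that $\mu_x\le Cw^{-1}$. Under (W2), $\RR$ only involves velocities with $\tb=\infty$. So $\BB^2=0$, and \eqref{scat} follows.

Assume (W1), and split $\BB=\BB_s+\BB_d$ into its specular and diffuse parts. Since $\phi$ is radial, $\mathcal S=\sum_i\BB_s^i$ satisfies $\mathcal S\phi\le\phi/\alpha_0$. Let $y_1,y_2,\dots$ be the finite or infinite sequence of reflection points of the backward specular trajectory from $(x,v)$. It depends on the direction of $v$ but not on $|v|$. Put
\[
\mathcal Ef(x,v)=\sum_i\alpha(y_i)\prod_{l<i}(1-\alpha(y_l))\,\mu_{y_i}(v)f(y_i),\qquad \VV=\mathcal J\mathcal E .
\]
Then $\mathcal S\BB_d=\mathcal E\mathcal J$, and expanding the powers of $\BB$ gives
\[
\sum_i\BB^i=\mathcal S+\mathcal E\Big(\sum_i\VV^i\Big)\mathcal J\mathcal S .
\]
For every wall temperature, $\int_0^\infty\mu_y(r\omega)r^3\,dr=1/\pi$. Hence $\VV1\le1-\pi_0$ and $\VV\ge\alpha_0\VV_0$. By Lemma \ref{lem:vis},
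\[
1-\VV^{i_0}1=\sum_{i<i_0}\VV^i(1-\VV1)\ge\alpha_0^{i_0}\sum_{i<i_0}\VV_0^i\pi_0\ge c .
\]
So $\sum_i\VV^i$ is bounded in the supremum norm. Since $|\mathcal Ef|\le Cw^{-1}\sup|f|$, we obtain \eqref{scat}.

Iterating the inequality for $f$ gives $f\le\sum_{i<l}\BB^i\phi+C_f\BB^l(1/w')$. The last term tends to zero as $l\to\infty$, by \eqref{scat}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
Start from $F^0=0$ and solve
\[
(\p_t+v\cdot\nabla_x+\nu[F^i])F^{i+1}=Q^+(F^i,F^i),\qquad F^{i+1}=\RR F^{i+1}\text{ on the wall},
\]
with datum $F_0$, by expanding in the number of reflections. By \eqref{scat} and \eqref{Q1} the series converges, $F^{i+1}\ge0$, and
\[
\sup wF^{i+1}\le CA+CT(\sup wF^i)^2\quad\text{on }[0,T].
\]
This gives a uniform bound for $T=c/(1+A)$. The difference $d^i=F^{i+1}-F^i$ solves the same linear problem with zero datum and source $Q^+(F^i+F^{i-1},d^{i-1})-F^i\nu[d^{i-1}]$. Hence $\sup w'|d^i|\le CAT\sup w'|d^{i-1}|$. For small $c$ the sequence converges to a solution. The same estimate proves uniqueness.
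\end{proof}

\section{The obstacle as a source in the whole space}

\subsection{The linearized semigroup}
Define $S(t)$ by iterating $S(t)g=S_0(t)g+\TT(KSg)(t)$. It commutes with the $\Pi_j$. By \eqref{K}, it grows at most like $e^{Ct}$ in the norms $\nn\cdot'_E$. The same is true for the norms $\sup e^{\pm\nu_*|x|/2}w'|g|$, because $\nu\ge\nu_*|v|$. On $\HH=L^2(\R^3_x;\mathfrak H)$ it is the semigroup of Proposition \ref{prop:EP}.

By \eqref{K} we can fix $L$ so that $\nn{\one_{|v|>L}Kg}'_E\le\frac12\nu_*\nn g'_E$. Put $K_L=\one_{|v|\le L}K$, and let $S_1(t)$ be the semigroup of $\p_t+v\cdot\nabla_x+\LL+K_L$. Then
\begin{equation}\label{S1}
\nn{S_1(t)g}'_E\le e^{-\nu_*t/2}\nn g'_E,\qquad \|K_Lg\|_\HH\le C\nn g'_{L^2}.
\end{equation}

\begin{lemma}\label{lem:semi}
If $g=\Pi_jg$, then $\nn{S(t)g}'_{L^2}\le Ce^{-cr_j^2t}\nn g'_{L^2}$. If in addition $Pg=0$, then
\[
\nn{S(t)g}'_{L^2}\le C\big(r_je^{-cr_j^2t}+e^{-ct}\big)\nn g'_{L^2}.
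\]
\end{lemma}
\begin{proof}
Let $\nn g'_{L^2}=1$. By Proposition \ref{prop:EP}, both bounds hold with the norm of $\HH$ on both sides. Write $S(t)g=g_1+g_2$ with $g_1=S_1(t)g$. Then $g_2=\int_0^tS(t-s)K_Lg_1\,ds$, so $\|g_2\|_\HH\le Ce^{-cr_j^2t}$ by \eqref{S1}.

Now let $Pg=0$ and $j\ge1$; for $j=0$ the two claims coincide. Since $\p_tPg_1=-P(v\cdot\nabla_xg_1)-PK_Lg_1$, the function $g_3=g_2+Pg_1$ vanishes at $t=0$ and solves
\[
(\p_t+v\cdot\nabla_x+\LL)g_3=(I-P)K_Lg_1+v\cdot\nabla_xPg_1-P(v\cdot\nabla_xg_1).
\]
The first term on the right is annihilated by $P$. The other two have $\HH$ norm at most $Cr_j\nn{g_1}'_{L^2}$. Hence $g_3$, and therefore $g_2$, has $\HH$ norm at most $C(r_je^{-cr_j^2t}+e^{-ct})$.

Since $a<\frac14$, in both cases
\[
\zeta(t):=\int e^{a|v|^2}\|S(t)g(\cdot,v)\|_{L^2}\,dv\le C\nn{g_1}'_{L^2}+C\|g_2\|_\HH
\]
obeys the required bound. By \eqref{K}, $y(t)=\nn{S(t)g}'_{L^2}$ satisfies
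\[
y(t)\le e^{-\nu_*t}+\int_0^te^{-\nu_*(t-s)}\big(\tfrac12\nu_*y(s)+C\zeta(s)\big)\,ds .
\]
Gronwall's lemma concludes the proof.
\end{proof}

\subsection{The beam}
By a \emph{pair} we mean $(F_1,F_2)$, where $F_2$ is a solution on $[0,T]$, $T<\infty$, and $F_1$ is either a solution or the constant $\mu$. We write $h_i=F_i-\mu$, assume $\nn{h_i(t)}_\infty\le A$, and put
\[
d=F_2-F_1,\qquad d_0=d(0),\qquad \MM_E=\sup_{t\le T}\varrho(t)\nn{d(t)}_E .
\]
Along free flights $(\p_t+v\cdot\nabla_x+\nu)d=H$, where
\[
H=Kd+N,\qquad N=Q(h_2,h_2)-Q(h_1,h_1)=Q(h_2,d)+Q(d,h_1).
\]
Note that $PN=0$ and that $H=0$ in $\OO$. On all of $\R^3\times\R^3$ define
\begin{equation}\label{split}
z=S_0(t)d_0+\TT H,\qquad b=d-z,\qquad \chi(x,v)=e^{-\kappa\tb(x,v)} .
\end{equation}
We call $b$ the beam.

\begin{lemma}\label{lem:beam}
We have $\varrho w|b|\le C_A\MM_\infty\chi$. Moreover
\[
\chi\le Ce^{-\nu_*|x|/2},\qquad \int\chi\,dx\le C\e^2,
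\]
and $\chi(x,\cdot)$ is supported in a cone of solid angle at most $C\e^2/(\e+|x|)^2$.
\end{lemma}
\begin{proof}
By \eqref{K}, \eqref{Qprod} and \eqref{gain}, $\varrho w|z|\le C_A\MM_\infty$. In $\OO$ we have $\chi=1$ and $b=-z$. For $x\in\bO$, the functions $d$ and $z$ solve the same equation along the last free flight. So $b=0$ if $t\le\tb$, and $b=e^{-\nu\tb}(d-z)(t-\tb,\xb,v)$ otherwise. The first claim follows from \eqref{weight}.

If $\chi>0$, the backward ray meets $B(0,\e)$, which gives the bound on the solid angle. Also $\kappa\tb\ge\frac12\nu_*(|x|-\e)$. For fixed $v$, the function $\chi$ is supported in a cylinder of radius $\e$, and the remaining claims follow.
\end{proof}

\begin{proposition}\label{prop:low}
With the exponents \eqref{expo}, $\varrho(t)\nn{S(t)d_0}_{B^\beta}\le C\nn{d_0}_{B^{1/2}}$, and
\[
\varrho(t)\nn{d(t)-S(t)d_0}_{B^\beta}\le C_A\e\,\MM_\infty+C\mathfrak N,\qquad \mathfrak N:=\sup_{s\le T}\varrho(s)\big(\nn N'_{p,\infty}+\nn N'_{L^2}\big).
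\]
\end{proposition}
\begin{proof}
We use the elementary bounds, valid for $0<r\le1$,
\[
r^{2\vartheta}e^{-cr^2t}\le\frac C{\varrho(t)},\qquad \int_0^tr^2e^{-cr^2(t-s)}\frac{ds}{\varrho(s)}\le\frac C{\varrho(t)} .
\]
The first one and Lemma \ref{lem:semi} prove the first claim with $\nn\cdot'$ on the left. The identity $Sd_0=S_0d_0+\TT KSd_0$ and \eqref{gain} remove the prime.

Next, $\tilde z=z-S(t)d_0$ satisfies $\tilde z=\TT(K\tilde z+Kb+N)$, so
\[
\tilde z(t)=\int_0^tS(t-s)(Kb+N)(s)\,ds .
\]
By Lemmas \ref{lem:besov} and \ref{lem:beam}, for every $j\ge0$,
\[
\varrho\nn{\Pi_jb}_{L^2}\le C_A\e\,\MM_\infty r_j^{3/2},\qquad \varrho\nn{\Pi_jN}'_{L^2}\le C\mathfrak N\,r_j^{1-\beta}.
\]
Since $PN=0$ and $\beta+\frac32\ge2$, Lemma \ref{lem:semi} gives
\[
r_j^\beta\nn{\Pi_j\tilde z(t)}'_{L^2}\le(C_A\e\,\MM_\infty+C\mathfrak N)\int_0^t\big(r_j^2e^{-cr_j^2(t-s)}+e^{-c(t-s)}\big)\frac{ds}{\varrho(s)} .
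\]
The equation for $\tilde z$ and \eqref{gain} again remove the prime. Finally $d-S(t)d_0=b+\tilde z$.
\end{proof}

\begin{lemma}\label{lem:short}
Let $\mu+h$ be a solution on $[0,T]$ with $\nn h_\infty\le A$ and $h(0)=h_0$. Then
\[
\nn{h(t)}_{L^2}\le C_{A,T}(\nn{h_0}_{L^2}+\e),\qquad \nn{h(t)}_{3,\infty}\le C_{A,T}(\nn{h_0}_{3,\infty}+\e^{2/3}).
\]
If $h_0=0$, then $w|h|\le C_{A,T}e^{-\nu_*|x|/2}$.
\end{lemma}
\begin{proof}
For the pair $(\mu,F)$ with $F=\mu+h$,
\begin{equation}\label{H}
H=Q^+(F+\mu,h)-F\nu[h].
\end{equation}
Hence $|h|\le|b|+S_0|h_0|+\TT\mathcal K|h|$, where $\mathcal Kg=C_A(Q^+(w^{-1},g)+w^{-1}\nu[g])$. The operator $\mathcal K$ is linear, positive, and bounded in the primed norms. We iterate this inequality. The $i$th remainder is at most $C_A(C_AT)^i/i!$ in $\nn\cdot'_\infty$, and the series converges in the primed version of each of the three norms. Lemma \ref{lem:beam} bounds $b$. One more use of the inequality, with \eqref{gain} or its analogue for the exponential weight, removes the prime.
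\end{proof}

\section{Difference estimates}

In this section $(F_1,F_2)$ is a pair with $\nu[F_1]\ge\nu_*\jv$. Put $\Phi=\MM_\infty^{1-\gamma}m(\varrho d)^\gamma$, which is a function of $(t,x)$, and
\[
I_0=w|d_0|(x-tv,v),\qquad I_1=\int_0^t\jv e^{-\kappa s}\Phi(t-s,x-sv)\,ds .
\]
Let $m_0(t)$ be a Borel function with $m(I_0/w)(t,x)\le m_0(t)$ for all $x$.

\begin{lemma}\label{lem:point}
Let $Y=\MM_\infty^{1-\gamma^2}\MM_{q,\infty}^{\gamma^2}+\e^{2\gamma}\MM_\infty$. For $x\in\bO$,
\begin{gather}
w|\varrho d|\le I_0+C_AI_1+\one_{\tb<t}\,\chi\,w|\varrho d|(t-\tb,\xb,v),\label{P1}\\
m(I_1/w)\le C\,\MM_\infty^{1-\gamma}\MM_{q,\infty}^\gamma,\label{P2}\\
I_1\le C_AY\frac\jv{|v|}+\MM_\infty^{1-\gamma}\int_0^t\jv e^{-\kappa s}m_0(t-s)^\gamma\,ds .\label{P3}
\end{gather}
\end{lemma}
\begin{proof}
Along free flights,
\[
(\p_t+v\cdot\nabla_x+\nu[F_1])d=Q^+(F_1+F_2,d)-F_2\nu[d].
\]
By Lemma \ref{lem:Q}, the right side is at most $C_A\jv\Phi/(\varrho w)$ in absolute value. Integrating and using \eqref{weight} gives \eqref{P1}.

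Minkowski's inequality gives $\|m(\varrho d)\|_{L^{q,\infty}}\le C\MM_{q,\infty}$. Hence $\|\Phi\|_{L^{q/\gamma,\infty}}\le C\MM_\infty^{1-\gamma}\MM_{q,\infty}^\gamma$. By H\"older's inequality in Lorentz spaces and the substitution $y=x-sv$,
\[
\int\jv^{-4}\Phi(t-s,x-sv)\,dv\le Cs^{-3\gamma/q}\,\MM_\infty^{1-\gamma}\MM_{q,\infty}^\gamma .
\]
Integrating against $e^{-\nu_*s/2}ds$ proves \eqref{P2}.

The last term of \eqref{P1} is at most $\MM_\infty\chi$. By Lemma \ref{lem:beam},
\[
m(\varrho d)\le m_0+C_A\MM_\infty^{1-\gamma}\MM_{q,\infty}^\gamma+C\MM_\infty\e^2|x|^{-2}.
\]
Therefore
\[
\Phi\le\MM_\infty^{1-\gamma}m_0^\gamma+C_A\MM_\infty^{1-\gamma^2}\MM_{q,\infty}^{\gamma^2}+C\MM_\infty\e^{2\gamma}|x|^{-2\gamma}.
\]
For some $s_0\in\R$ we have $|x-sv|\ge|v||s-s_0|$ for all $s$. Since $2\gamma<1$,
\[
\int_0^\infty\jv e^{-\kappa s}|x-sv|^{-2\gamma}\,ds\le C(\jv/|v|)^{2\gamma}\le C\jv/|v| .
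\]
This proves \eqref{P3}.
\end{proof}

\begin{proposition}\label{prop:diff}
For every $A$ there is $\eta_A\in(0,1)$ with the following property. Let $\e\le\eta_A$, and let $F_1,F_2$ be solutions on $[0,T]$ with
\[
\nn{h_i(t)}_\infty\le A,\qquad \nn{h_i(t)}_{3,\infty}\le\eta_A,\qquad \nu[F_1]\ge\nu_*\jv .
\]
Then, for $\vartheta\in\{0,\theta\}$ and uniformly in $T$,
\[
\MM_\infty+\MM_{q,\infty}+\MM_{B^\beta}\le C_A[d_0].
\]
\end{proposition}
\begin{proof}
The hypotheses imply that $\MM_\infty$ and $\MM_{q,\infty}$ are finite. Let $D=\nn{d_0}_\infty\le\MM_\infty$ and $Y'=Y+\MM_\infty^{1-\gamma}D^\gamma$. Taking $m_0=CD$ in \eqref{P3} gives $I_0+C_AI_1\le C_AY'\jv/|v|$. Both $F_i$ are solutions, so $d=\RR d$ at $(t-\tb,\xb,v)$. By \eqref{P1} and Lemma \ref{lem:scat},
\[
w|\varrho d|\le C_AY'\jv/|v|,\qquad\text{and hence}\qquad m(\varrho d)\le C_AY' .
\]
The singularity at $v=0$ has disappeared in the average. Now $I_1\le C_A\MM_\infty^{1-\gamma}Y'^\gamma$, and a second use of Lemma \ref{lem:scat} gives $\MM_\infty\le CD+C_A\MM_\infty^{1-\gamma}Y'^\gamma$. By Young's inequality $\MM_\infty\le C_A(D+Y')$. Using it again, and taking $\e$ small, we obtain $\MM_\infty\le C_A(D+\MM_{q,\infty})$.

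Lemma \ref{lem:besov} gives $\MM_{q,\infty}\le\delta\MM_\infty+C_\delta\MM_{B^\beta}$ for every $\delta>0$. Therefore
\begin{equation}\label{D1}
\MM_\infty+\MM_{q,\infty}\le C_A(D+\MM_{B^\beta}).
\end{equation}

Fix $q_2\in(q,6)$, and define $q_1\in(3,6)$ by $1/q_1+1/q_2=1/2$. By interpolation,
\[
\nn{h_i}_{L^{q_1}}\le C_A\eta_A^{1/2},\qquad \nn d_{L^{q_2}}\le C(\nn d_{q,\infty}+\nn d_\infty).
\]
We use \eqref{Qprod} for $L^{q_1}\times L^{q_2}\to L^2$ and for $L^{3,\infty}\times L^{q,\infty}\to L^{p,\infty}$. Proposition \ref{prop:low} then gives
\[
\MM_{B^\beta}\le C\nn{d_0}_{B^{1/2}}+C_A(\e+\eta_A^{1/2})(\MM_\infty+\MM_{q,\infty}).
\]
For small $\eta_A$, this and \eqref{D1} prove the proposition.
\end{proof}

\section{Global bounds for large data}

Let $F_0\ge0$ satisfy the first two conditions in \eqref{data}, and let $\lambda=\e+\|g_0\|_{L^2}\le1$. In this section $C_*$ denotes constants that depend on $A_*$, but not on the parameters $A,\Lambda$ below. By Lemmas \ref{lem:loc} and \ref{lem:short}, there is $\tau=\tau(A_*)\in(0,1]$ such that the solution $F=\mu+h$ exists on $[0,\tau]$ and satisfies there
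\begin{equation}\label{early}
\nn h_\infty\le C_*,\qquad \nn h_{L^2}\le C_*\lambda,\qquad \nn h_{3,\infty}\le C_*\lambda^{2/3}.
\end{equation}

\begin{lemma}\label{lem:boot}
There is $A_0=A_0(A_*)\ge A_*$ with the following property. Let $A\ge A_0$ and $\Lambda\ge1$, and let $\lambda$ be small in terms of $A_*,A,\Lambda$. Suppose that the solution exists on $[0,T]$, $T\ge\tau$, with
\[
\nn h_\infty\le A,\qquad \nn h_{3,\infty}\le\Lambda\lambda^{2/3}.
\]
Then $\nu[F]\ge\nu_*\jv$ on $[\tau,T]$, and on $[0,T]$
\[
\nn h_\infty\le A_0,\qquad \nn h_{B^{1/2}}\le C_A\Lambda^{\frac34(2-\gamma)}\lambda,\qquad \nn h_{3,\infty}\le C_A\Lambda^{1-\frac\gamma2}\lambda^{2/3}.
\]
Here $C_A$ may depend on $A_*$ but not on $\Lambda$ or $T$.
\end{lemma}
\begin{proof}
\textbf{(Step 1: Small averages)} We apply Lemma \ref{lem:point} to the pair $(\mu,F)$ with $\vartheta=0$. Since $I_0\le g_0(x-tv)$, the Cauchy--Schwarz inequality allows the choice $m_0(t)=C\lambda t^{-3/2}$. Splitting the integral at $t/2$ shows that $\int_0^t\jv e^{-\kappa s}(t-s)^{-1/6}ds\le Ct^{-1/6}$. Hence, for $t\ge\tau/2$,
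\begin{gather}
m(h\one_{\tb=\infty})\le\sigma,\label{B1}\\
w|h|\le g_0(x-tv)+\sigma\frac\jv{|v|}+\one_{\tb<t}\,\chi\,w|h|(t-\tb,\xb,v).\label{B2}
\end{gather}
Here $\sigma>0$ is independent of $T$, and $\sigma\to0$ as $\lambda\to0$ with $A_*,A,\Lambda$ fixed.

\textbf{(Step 2: The collision frequency)} Let $\Sigma=\{1\le|v|\le2\}$. We claim that for $t\ge\tau$ and $x\in\bO$,
\begin{equation}\label{half}
F\ge c_1-|h|\one_{\tb=\infty}
\end{equation}
on the intersection of $\Sigma$ with some half-space through the origin. Here $c_1>0$ depends only on $U$ and the wall. Where $\tb=\infty$, \eqref{half} holds with $c_1=\min_\Sigma\mu$. If $|x|\ge\e$, or if (W2) holds, then $\tb=\infty$ on a half-space of velocities, and the claim follows.

It remains to treat $|x|\le\e$ under (W1). If $v\in\Sigma$ and $\tb<\infty$, then $\tb\le2\e$. Since $F\ge0$ and $\nu[F]\le C_A$ on $\Sigma$, for small $\e$ and $t>2\e$ we have
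\begin{equation}\label{lowerF}
F(t,x,v)\ge e^{-C_A\e}\alpha_0\,\mu_{\xb}(v)\,\mathcal JF(t-\tb,\xb)\ge c\,\mathcal JF(t-\tb,\xb).
\end{equation}
By \eqref{B1}, $\mathcal JF\ge c\pi_0-C\sigma$ for $t\ge\tau/2$. Inserting \eqref{lowerF} into the definition of $\mathcal JF$, we obtain by induction, with a constant $c\le1$,
\[
\mathcal JF(t,\cdot)\ge c^{i+1}\VV_0^i\pi_0-C\sigma\qquad\text{for }t\ge\tau/2+2i\e .
\]
By Lemma \ref{lem:vis}, $\mathcal JF\ge c$ for $t\ge3\tau/4$ once $\lambda$ is small. Now \eqref{lowerF} proves \eqref{half}.

From \eqref{half} and \eqref{B1} we get $\nu[F]\ge(c_2-C\sigma)\jv$, where $c_2>0$ depends only on $c_1$. Neither constant involves $\nu_*$. We fix $\nu_*\le c_2/2$ once and for all, and the first claim follows.

\textbf{(Step 3: The amplitude)} On the wall $|h|\le\RR|h|+|\RR\mu-\mu|$, and $w|\RR\mu-\mu|\le C$. We use \eqref{B2} for $t\ge\tau$ and \eqref{early} for $t\le\tau$. Lemma \ref{lem:scat} gives
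\[
w|h|\le C_*+C\sigma\jv/|v| .
\]
So $wF\le C_*$ for $|v|\ge\sigma$. The remaining part $F''=F\one_{|v|<\sigma}$ satisfies $|F''|_w\le C_A$ and $m(F'')\le C_A\sigma^3$. By \eqref{Q1}, for small $\lambda$,
\[
wQ^+(F,F)\le C_*+C_A\sigma^{3\gamma}\le C_* .
\]
We now integrate $(\p_t+v\cdot\nabla_x+\nu[F])F=Q^+(F,F)$ from time $\tau$, using Step 2 and \eqref{early}. This gives
\[
F\le C_*w^{-1}+\one_{\tb<t-\tau}\RR F(t-\tb,\xb,v).
\]
By Lemma \ref{lem:scat}, $\nn h_\infty\le A_0$ with $A_0$ depending only on $A_*$.

\textbf{(Step 4: The critical norm)} Fix $t\ge\tau$, and put $\psi(v)=\|h(t,\cdot,v)\|_{L^4}$. The inequality $\|f\|_{L^4}\le C\|f\|_{L^{3,\infty}}^{3/4}\|f\|_{L^\infty}^{1/4}$ gives $|\psi|_w\le C_A\Lambda^{3/4}\lambda^{1/2}$. By \eqref{B2},
\[
w|h|\le g_0(x-tv)+A\chi+\min\{w|h|,\sigma\jv/|v|\}.
\]
Applying the same inequality to the last term, we find
\[
w\psi\le C_A\lambda^{1/2}+C\Lambda^{3/4}\lambda^{1/2}(\sigma\jv/|v|)^{1/4}.
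\]
If $\lambda$ is so small that $\Lambda^3\sigma\le1$, then $m(\psi)\le C_A\lambda^{1/2}$. For $N=Q(h,h)$, Minkowski's inequality and Lemma \ref{lem:Q} give
\[
\nn N'_{L^2}\le C|\psi|_w^{2-\gamma}m(\psi)^\gamma\le C_A\Lambda^{\frac34(2-\gamma)}\lambda .
\]
Also $\nn N'_{3/2,\infty}\le C\Lambda^2\lambda^{4/3}\le\lambda$ for small $\lambda$. We apply Proposition \ref{prop:low} with initial time $\tau$, where $\nn{h(\tau)}_{B^{1/2}}\le C_*\lambda$ by \eqref{early}. This proves the bound in $B^{1/2}$ on $[\tau,T]$. Lemma \ref{lem:besov} gives the bound in weak $L^3$. On $[0,\tau]$ both follow from \eqref{early}.
\end{proof}

\begin{proposition}\label{prop:global}
If $\lambda$ is small in terms of $A_*$, the solution is global. It satisfies $\nu[F]\ge\nu_*\jv$ for $t\ge\tau$, and for all $t\ge0$
\[
\nn h_\infty\le A_0,\qquad \nn h_{B^{1/2}}\le C_*\lambda,\qquad \nn h_{3,\infty}\le C_*\lambda^{2/3}.
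\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:loc} there are $\tau'\in(0,1]$ and $A\ge A_0$, depending only on $A_0$, such that a solution with $\nn{h(T)}_\infty\le A_0$ extends to $[T,T+\tau']$ with $\nn h_\infty\le A$. Suppose that the conclusion of Lemma \ref{lem:boot} holds on $[0,T]$. By Lemma \ref{lem:short}, on $[0,T+\tau']$
\[
\nn h_{3,\infty}\le C_A\Lambda^{1-\gamma/2}\lambda^{2/3}\le\Lambda\lambda^{2/3},
\]
provided that $\Lambda$ is large. We fix such a $\Lambda$, also larger than the constant in \eqref{early}, and then take $\lambda$ small. Lemma \ref{lem:boot} applies on $[0,\tau]$, and by induction on $[0,\tau+i\tau']$ for every $i$.
\end{proof}

\section{Proof of the Theorems}

\subsection{Proof of Theorem \ref{thm:main}}\

\emph{The steady flow.} Let $F^\circ$ be the solution with datum $\mu$. Proposition \ref{prop:global} applies with $A_*=1$ and $\lambda=\e$. For small $\e$, Proposition \ref{prop:diff} applies to $F^\circ(\cdot+\tau)$ and $F^\circ(\cdot+\tau+s)$ for any $s\ge0$. Hence
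\[
\nn{F^\circ(t+s)-F^\circ(t)}_\infty+\nn{F^\circ(t+s)-F^\circ(t)}_{B^\beta}\le C(1+t)^{-\theta},\qquad t\ge\tau,
\]
uniformly in $s$, with $\beta=\frac12+2\theta$. So $F^\circ(t)$ converges in these norms to a limit $F_*\ge0$. Passing to the limit in \eqref{mild} for the time translates of $F^\circ$ shows that $F_*$ is a steady solution. The bounds \eqref{steadybd} and $\nu[F_*]\ge\nu_*\jv$ pass to the limit. The decay at infinity follows from the last claim of Lemma \ref{lem:short} and the uniform convergence.

\emph{Part (1).} Combine Proposition \ref{prop:global} with Proposition \ref{prop:diff}, taking $F_1=F_*$ and $F_2=F$.

\emph{Part (2).} Let $\mu+h$ be the solution, and let $A_1$ bound $\nn{h_*}_\infty$. Suppose that on $[0,T]$
\begin{equation}\label{stabboot}
\nn h_\infty\le A_1+1,\qquad \nn h_{3,\infty}\le\eta' .
\end{equation}
By Lemmas \ref{lem:loc} and \ref{lem:short}, the solution extends by a fixed time step with $\nn h_\infty\le A$ and $\nn h_{3,\infty}\le C_A(\eta'+\e^{2/3})$, where $A$ depends only on $A_1$. We fix $\eta'$, and take $\e_0$ small, so that the last bound is at most $\eta_A$. Proposition \ref{prop:diff} with $\vartheta=0$ gives, on the extended interval,
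\[
\nn{h-h_*}_\infty+\nn{h-h_*}_{3,\infty}\le C_A\delta_0 .
\]
For small $\delta_0$ and $\e_0$ this restores \eqref{stabboot}, which holds at $T=0$ by Lemma \ref{lem:besov}. So the solution is global, and the case $\vartheta=\theta$ gives \eqref{decay}.

\emph{Part (3).} Let $\mu+h$ be such a steady solution. We first show that $\nn h_{B^{1/2}}<\infty$. Proposition \ref{prop:low} for the pair $(\mu,\mu+h)$, with $\vartheta=0$, shows that $\nn{h-S(t)h}_{B^{1/2}}$ is bounded uniformly in $t$. Balls of $B^{1/2}$ are closed under convergence of distributions, by weak compactness in $L^2$ for each $j$ and the uniform smallness in $L^\infty$ of the tails $\sum_{j\ge i}\Pi_j$. So it suffices to show that $S(t)h(\cdot,v)\to0$ as a distribution, for each $v$.

Split $h$ at $|x|=L't$. The inner part has $\nn\cdot_{L^2}$ norm at most $C(L't)^{1/2}$, because $h$ is in weak $L^3$. By Lemma \ref{lem:semi}, its image under $S(t)$ is $O(t^{-1/8})$ in $\nn\cdot'_{B^{5/4}}$. The outer part satisfies
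\[
e^{-\nu_*|x|/2}w'\big|S(t)(h\one_{|x|>L't})\big|\le Ae^{Ct-\nu_*L't/2},
\]
which tends to zero if $L'$ is large. Thus $[h-h_*]<\infty$. For small $\eta$, Proposition \ref{prop:diff} gives $\nn{h-h_*}_\infty\le C(1+t)^{-\theta}$ for all $t$. Hence $h=h_*$. \qed

\subsection{Proof of Theorem \ref{thm:fm}}
Letting $t\to\infty$ in \eqref{split} for the pair $(\mu,F_*)$ gives
\begin{equation}\label{steadysplit}
h_*=b+z,\qquad z=\int_0^\infty e^{-\nu s}H(x-sv,v)\,ds,\qquad w|b|\le C\chi,
\end{equation}
with $H$ as in \eqref{H}. For $l=1,2,3$, put $a^{(l)}=4^{-l}a$ and
\[
\mathcal N_lg(x)=\big\|e^{a^{(l)}|v|^2}g(x,v)\big\|_{L^{5/3}_v}.
\]
By \eqref{Q2} and H\"older's inequality, $|H|\le Ce^{-a^{(l)}|v|^2/2}\mathcal N_lh_*$. Hence
\begin{equation}\label{zpoint}
|z(x,v)|\le Ce^{-a^{(l)}|v|^2/2}\int_0^\infty e^{-\nu_*s}\mathcal N_lh_*(x-sv)\,ds .
\end{equation}
For $l=1,2$ this gives $\mathcal N_{l+1}z\le C\mathcal A\mathcal N_lh_*$, where $\mathcal A$ is the monotone sublinear operator
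\[
\mathcal Af(x)=\Big\|e^{-a^{(3)}|v|^2}\int_0^\infty e^{-\nu_*s}f(x-sv)\,ds\Big\|_{L^{5/3}_v}.
\]
For fixed $s$, the $\frac53$th power of the $L^{5/3}_v$ norm is the convolution of $f^{5/3}$ with a Gaussian of width $s$. By Young's inequality, the contribution of $s$ maps $L^2$ to $L^4$, and $L^4$ to $L^\infty$, with norm $Cs^{-3/4}e^{-\nu_*s}$. So $\mathcal A$ is bounded $L^2\to L^4$, $L^4\to L^\infty$, and $L^\infty\to L^\infty$.

By \eqref{steadybd}, Lemma \ref{lem:besov} and Minkowski's inequality, $\mathcal N_1h_*=O(\e)$ in $L^2+L^\infty$. Hence $\mathcal N_2z=O(\e)$ in $L^4+L^\infty$. By Lemma \ref{lem:beam}, $\mathcal N_lb\le C(\e/(\e+|x|))^{6/5}$, so
\[
\int_0^\infty\mathcal N_lb(x-sv)\,ds\le C\e/|v|,\qquad \mathcal A\mathcal N_2b\le C\e .
\]
It follows that $\mathcal N_3z\le C\e$. Then \eqref{zpoint} with $l=3$ gives
\[
|z|\le C\e\phi,\qquad \phi:=|v|^{-1}e^{-c|v|^2}.
\]

Let $|x|\le\e$. If $\tb=\infty$, then $F_*-F_{\rm fm}=z$. Otherwise $\tb\le2\e/|v|$ and
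\[
F_*-F_{\rm fm}=\BB(F_*-F_{\rm fm})+\int_0^{\tb}Q(F_*,F_*)(x-sv,v)\,ds .
\]
Thus $f=|F_*-F_{\rm fm}|\one_{|x|\le\e}$ satisfies $f\le C\e\phi+\BB f$, and Lemma \ref{lem:scat} concludes the proof. \qed

\subsection{Proof of Theorem \ref{thm:far}}
Here $\e$ is fixed, constants may depend on it, and $\hat f(k)=\int e^{-ik\cdot x}f\,dx$.

\textbf{(Step 1: The source)} By \eqref{steadysplit},
\[
(v\cdot\nabla_x+\LL)z=g:=Kb+Q(h_*,h_*).
\]
Since $b$ decays exponentially in $x$, we have $P\hat g(k)=\mathfrak s+O(|k|)$ with $\mathfrak s=P\int\nu b\,dx$.

Fix $v\ne0$. By Sard's theorem, almost every line parallel to $v$ crosses $\p\OO$ transversally, at finitely many points. On such a line $b$ vanishes upstream, solves $(v\cdot\nabla_x+\nu)b=0$ between crossings, and has the same jumps as $h_*$. Therefore
\[
\int\nu b\,dx=\int_{\p\OO}(v\cdot n)h_*\,dS=\int_{\p\OO}(v\cdot n)F_*\,dS .
\]
The wall conserves mass. Hence
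\begin{equation}\label{moments}
\int(v-U)\,\mathfrak s\,dv=-\DD,\qquad \frac13\int|v-U|^2\mathfrak s\,dv=\mathfrak e:=\frac23(\mathfrak q+U\cdot\DD).
\end{equation}

\textbf{(Step 2: The leading term)} Suppose that $\nn{h_*}_{L^q}<\infty$ for some $q\in(2,4)$, and put $z_1=\int_0^\infty S_1(t)g\,dt$. By \eqref{Qprod} and \eqref{S1}, $g$ and $z_1$ have finite primed norms in $L^{q/2}$ and in $L^2$. By the Hausdorff--Young and Minkowski inequalities,
\[
\Xi(k):=1+\|K_L\hat z_1(k)\|_{\mathfrak H}+m(\hat z_1(k))\in L^{q/(q-2)}(|k|\le1).
\]
The function $z_2=z-z_1$ satisfies $z_2=S(t)z_2+\int_0^tS(s)K_Lz_1\,ds$. By Lemma \ref{lem:semi}, $\Pi_jz_2=\int_0^\infty S(s)\Pi_jK_Lz_1\,ds$. The equation for $z_1$ gives
\[
PK_L\hat z_1=P\hat g-P(iv\cdot k\,\hat z_1)=\mathfrak s+O(|k|\Xi).
\]
Let $\Delta_l=|U\cdot k+c_l|k||+|k|^2$. For small $|k|$, both $|\lambda_l|$ and $|\lambda_l^0|$ are comparable to $\Delta_l$, and $|k|^2\le\Delta_l\le C|k|$. Proposition \ref{prop:EP} then yields
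\begin{equation}\label{expand}
\hat z_2=\sum_l\frac{P_l^0\mathfrak s}{\lambda^0_l}+\mathfrak r,\qquad \|\mathfrak r\|_{\mathfrak H}\le C\,\Xi\sum_l\frac{|k|}{\Delta_l}.
\end{equation}
Since $U\ne0$, the variable $U\cdot\hat k$ is uniformly distributed on $[-|U|,|U|]$. It follows that $\|\Delta_l^{-1}\|_{L^{p_1}(D_j)}\le Cr_j^{4/p_1-2}$ for $p_1>1$ and $j\ge1$. Hence the sum in \eqref{expand} is bounded in $L^2(D_j;\mathfrak H)$, uniformly in $j$. H\"older's inequality with $1/p_1=2/q-1/2$ gives, for large $j$,
\begin{equation}\label{rem}
\|\mathfrak r\|_{L^2(D_j;\mathfrak H)}\le Cr_j^{8/q-3}.
\end{equation}
We apply \eqref{K} to $z=\int_0^\infty S_0(s)(Kz+g)\,ds$, as at the end of the proof of Lemma \ref{lem:semi}, and remove the prime as in \eqref{gain}. This gives
\[
\nn{\Pi_jh_*}_{L^2}\le C+C\|\Pi_jz_2\|_\HH\le C\big(1+r_j^{8/q-3}\big).
\]

By \eqref{steadybd}, we may first take $q\in(3,\frac{64}{21})$. Then $h_*\in B^\beta$ with $\beta=3-8/q<\frac38$. By Lemma \ref{lem:besov}, $\nn{h_*}_{L^q}<\infty$ for some $q<\frac83$. With this new $q$, the bounds \eqref{rem} are square summable.

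\textbf{(Step 3: The pressure)} The functional that defines $\mathsf p$ is the scalar product with $c_s(\phi_++\phi_-)/\sqrt2$ in $\mathfrak H$. By \eqref{moments} and Step 2, for small $|k|$,
\begin{equation}\label{phat}
\hat{\mathsf p}=\frac12\sum_\pm\frac{\mathfrak e\mp c_s\DD\cdot\hat k}{i(U\cdot k\pm c_s|k|)+a_+|k|^2}+\text{a square integrable function}.
\end{equation}
Away from $k=0$, $\hat{\mathsf p}$ is square integrable by \eqref{steadybd}. If $|U|<c_s$, the sum in \eqref{phat} is $O(|k|^{-1})$. This proves (1).

Let $|U|\ge c_s$, and consider the $k\in D_j$ with $0\le U\cdot\hat k+c_s\le r_j$. This set has measure comparable to $r_j^4$. On it the denominator with the sign $-$ has modulus at least $cr_j$. The one with the sign $+$ has modulus at most $Cr_j^2$ and is invariant under rotations about $U$. The mean of its numerator under these rotations is $\mathfrak e+c_s^2U\cdot\DD/|U|^2+O(r_j)$. If the condition in (2) holds, the $L^2(D_j)$ norms of the sum in \eqref{phat} are bounded below for large $j$. Hence $\mathsf p\notin L^2$.

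For a convex specular obstacle $\mathfrak q=0$, and Theorem \ref{thm:fm} gives
\[
\e^{-2}\DD=-\int_{\p\OO_1}\wp(-U\cdot n)\,n\,dS+O(\e),\qquad \wp(y)=\sqrt{\frac2\pi}\int_0^\infty s^2e^{-(s-y)^2/2}\,ds,
\]
where the constant in $O(\e)$ is independent of $\e$. The function $\wp$ is strictly increasing, and $\int_{\p\OO_1}n\,dS=0$. So $U\cdot\DD>0$ for small $\e$, which completes (2).

Finally, let $W_t$ be $t$ times the uniform probability measure on $\{|x|=c_st\}$, so that $\hat W_t=\sin(c_st|k|)/(c_s|k|)$. Put
\[
G_t=e^{a_+t\Delta_x}\big(\mathfrak e\,\p_tW_t+c_s^2\DD\cdot\nabla_xW_t\big),\qquad \mathsf p_0(x)=\int_1^\infty G_t(x-tU)\,dt .
\]
The integral converges because $\|G_t\|_{L^\infty}\le Ct^{-3/2}$. The first term on the right of \eqref{phat} equals $\int_0^\infty e^{-itU\cdot k}\hat G_t\,dt$, so $\mathsf p-\mathsf p_0\in L^2$. For $t\ge1$ we have $|G_t(y)|\le Ce^{-c(|y|-c_st)^2/t}$. If $|U|>c_s$ and $\Gamma$ is as in (3), homogeneity and compactness give $|x-tU|-c_st\ge c(|x|+t)$ for $x\in\Gamma$ and $t\ge0$. Hence $|\mathsf p_0|\le Ce^{-c|x|}$ on $\Gamma$, which proves (3). \qed

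\end{document}
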